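\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Def}[thm]{Definition}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
\begin{document}
\title[Local masses of Toda systems]{On Toda Systems of Arbitrary Rank with Arbitrary Singularities: The Exact Set of Local Masses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{35J60, 35B44}
\keywords{Toda system, blowup solutions, local mass, Pohozaev identity, Harnack type inequality, Weyl chamber}

\begin{abstract}
For the Toda system of any simple Lie algebra, with a singular source of any strength and coefficients that are Lipschitz in a cone metric, we determine exactly which vectors are local masses of blowup solutions. (i) They correspond to the final velocities of a billiard in the Weyl chamber which may also be deflected, at constant speed, by positive lattice vectors. (ii) For integer strengths they are all the vectors of nonnegative even integers that satisfy the Pohozaev identity on each component of their support. (iii) The inequality $u_i^k(x)+2\log|x|\le C$ holds for all blowup solutions if and only if the strength avoids an explicit locally finite family of hyperplanes. This criterion is also sharp for coefficients bounded in $C^1$.
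\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a closed Riemann surface of area $1$ and let $\mathbf K=(k_{ij})_{n\times n}$ be the Cartan matrix of a simple Lie algebra. The Toda system with sources at a finite set $\mathcal V\subset M$ is
\begin{equation}\label{global}
\Delta_gu_i+\sum_{j=1}^nk_{ij}\rho_j\Big(\frac{h_je^{u_j}}{\int_Mh_je^{u_j}}-1\Big)=4\pi\sum_{p\in\mathcal V}\alpha_{p,i}(\delta_p-1),
\end{equation}
where $h_i>0$, $\rho_i>0$ and $\alpha_{p,i}>-1$. For $n=1$ it describes conformal metrics with conic singularities. For $A_n$ it contains the Pl\"ucker formulas for holomorphic curves in $\mathbb{CP}^n$, and it also arises as a limit of Chern--Simons models; see \cite{lwyz} for references.

Compactness for \eqref{global}, and with it the degree theory, depends on the mass that solutions can concentrate at a point. This is a local problem. Let $u^k=(u_1^k,\dots,u_n^k)$ solve
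\begin{equation}\label{local}
\Delta u_i^k+\sum_{j=1}^nk_{ij}h_j^ke^{u_j^k}=4\pi\alpha_i\delta_0\quad\text{in }B_1\subset\mathbb R^2,\qquad \mu_i:=1+\alpha_i>0.
\end{equation}
We suppose that for some $C$ and $\theta\in(0,1]$ independent of $k$,
\begin{equation}\label{H}
h_i^k(0)=1,\qquad |\nabla\log h_i^k(x)|\le C|x|^{\theta-1}.
\end{equation}
The $C^1$ bound assumed in \cite{lwyz} is the case $\theta=1$. In general \eqref{H} is a Lipschitz bound in a cone metric. Unlike the case $\theta=1$, this condition is preserved in both directions by the substitutions $x\mapsto x^N$, which transform systems \eqref{local} into one another. On the solutions we make the usual assumptions:
\begin{equation}\label{A}
\left\{\begin{array}{l}
u_i^k\text{ is uniformly bounded above on compact subsets of }\overline B_1\setminus\{0\},\\
\operatorname{osc}_{\partial B_1}u_i^k\le C,\qquad \int_{B_1}h_i^ke^{u_i^k}\le C.
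\end{array}\right.
\end{equation}
Along a subsequence the \emph{local mass} $\sigma=(\sigma_1,\dots,\sigma_n)$ is defined by
$$\sigma_i=\lim_{r\to0}\lim_{k\to\infty}\frac1{2\pi}\int_{B_r}h_i^ke^{u_i^k}.$$
We allow $\sigma=0$, which means that there is no blowup.

For $n=1$ the local masses are known from \cite{bm,ls,li,bt}, and for $A_2$ without source from Jost--Lin--Wang \cite{jlw}. Lin--Wei--Zhang \cite{lwz} gave an algorithm producing a finite list of candidates for $A_2$ with a source. For all systems of rank two, Lin--Wei--Yang--Zhang \cite{lwyz} proved that $\sigma_i\in2(\mathbb Z\mu_1+\mathbb Z\mu_2+\mathbb Z)$. When $1,\mu_1,\mu_2$ are rationally independent they showed that $\sigma$ belongs to a list indexed by the Weyl group, and that
\begin{equation}\label{harnack}
u_i^k(x)+2\log|x|\le C\quad\text{in }B_1,\quad\text{for all }i.
\end{equation}
They also asked which candidates really occur. Necessary conditions for $A_n,B_n,C_n,G_2$ were obtained by Lin--Yang--Zhong \cite{lyz}. The recent degree formula for $A_2$ in \cite{llwyz} likewise rests on a list of candidates. For \emph{constant} coefficients, Nie \cite{nie1,nie2} proved that the local masses are exactly those given by the Weyl group.

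In this paper we find a necessary and sufficient condition for variable coefficients. Let $\fa$ be a Euclidean space with a basis $e_1,\dots,e_n$ such that $(e_i,e_j)=d_ik_{ij}$, $d_i>0$. For $v\in\fa$ we write
$$v=\sum_i\omega_i(v)e_i,\qquad v_i=(e_i,v)/d_i,\qquad r_iv=v-v_ie_i.$$
The reflections $r_i$ generate the Weyl group $W$. Let $\mu,\one\in\fa$ be the vectors whose components $v_i$ are $\mu_i$ and $1$, respectively, and set
$$\mathcal C=\{v: v_i<0\text{ for all }i\},\qquad Q=\sum_i\mathbb Ze_i,\qquad Q_+=\sum_i\mathbb Z_{\ge0}e_i.$$
The support $\{i:\omega_i(\beta)\neq0\}$ of $\beta\in Q_+$ splits into connected components in the Dynkin diagram. Accordingly $\beta$ is a sum of mutually orthogonal \emph{components}. We say that $\beta$ is \emph{resonant with} $\gamma\in\fa$ if $|\gamma-\beta'|=|\gamma|$ for every component $\beta'$ of $\beta$.

\begin{Def}\label{traj}
A trajectory is a continuous piecewise linear path $y:(-\infty,0]\to\overline{\mathcal C}$ with initial velocity $\mu$ and finitely many corners, all in $(-\infty,0)$, which lies in $\mathcal C$ away from its corners. At each corner the velocity $\gamma$ changes in one of two ways:

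\noindent{\rm(W)} $y_i=0$ for exactly one $i$, and $\gamma$ becomes $r_i\gamma$;

\noindent{\rm(L)} $y\in\mathcal C$, and $\gamma$ becomes $\gamma-\beta$, where $\beta\in Q_+\setminus\{0\}$ is resonant with $\gamma$.

\noindent We let $\Sigma(\mu)$ be the set of $\sigma$ such that $\mu-\frac12\sum_i\sigma_ie_i$ is the final velocity of a trajectory.
\end{Def}

\begin{thm}\label{main}
For every simple Lie algebra and all $\alpha_i>-1$, the set of local masses of sequences satisfying \eqref{local}--\eqref{A} is exactly $\Sigma(\mu)$.
\end{thm}

All velocities lie in the finite set $\{\gamma\in W\mu+Q:|\gamma|=|\mu|\}$, and none is repeated along a trajectory. Thus $\Sigma(\mu)$ is computed by testing finitely many systems of linear equations and inequalities. Corners of type (W) alone give the Weyl masses
$$\Gamma(\mu)=\Big\{\sigma:\ \mu-\tfrac12\sum_i\sigma_ie_i\in W\mu\Big\}.$$
A corner of type (L) represents a cluster of bubbles near the source, but not centered at it. In two main cases the position of the trajectory drops out of the answer.

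\begin{thm}\label{integer}
Let all $\alpha_i$ be nonnegative integers. The following are equivalent.
\begin{enumerate}
\item $\sigma\in\Sigma(\mu)$.
\item All $\sigma_i$ are nonnegative even integers, and for each connected component $S$ of $\{i:\sigma_i\ne0\}$,
\begin{equation}\label{PI}
\sum_{i,j\in S}d_ik_{ij}\sigma_i\sigma_j=4\sum_{i\in S}d_i\mu_i\sigma_i.
\end{equation}
\item $\sigma$ is the local mass of a sequence satisfying \eqref{local}--\eqref{A} with $\theta=1$ and with strengths $\alpha^k\to\alpha$ in place of $\alpha$.
\end{enumerate}
\end{thm}

Converging strengths are allowed in \cite{lwz,llwyz} as well. For example, if $\mathbf K=A_2$ and $\alpha=(0,3)$, then besides the Weyl masses there are exactly four others:
$$(6,2),\quad(8,4),\quad(6,12),\quad(8,12).$$

\begin{cor}\label{two}
Let $n=2$ and $\alpha_1,\alpha_2>-1$. The local masses are the points of the ellipse \eqref{PI}, with $S=\{1,2\}$, that can be reached from $(0,0)$ by finitely many steps between points of the ellipse, each of which either increases one entry and fixes the other, or adds nonnegative even integers to both entries.
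\end{cor}

Next we identify the exact condition for the Harnack type inequality.

\begin{thm}\label{simple}
Suppose that
\begin{equation}\label{nonres}
|\mu-\beta|\ne|\mu|\quad\text{for all }\beta\in Q\setminus\{0\}.
\end{equation}
Then every sequence satisfying \eqref{local}--\eqref{A} satisfies \eqref{harnack}, and $\Sigma(\mu)=\Gamma(\mu)$. If \eqref{nonres} fails, there is such a sequence, with $\alpha$ fixed and $h_i^k\to1$ in $C^1(\overline B_1)$, which violates \eqref{harnack}.
\end{thm}

Condition \eqref{nonres} is open and dense, and it follows from rational independence. For $n=1$ it says that $\alpha$ is not an integer, in agreement with \cite{kl}. By the usual argument, the list $\Sigma$ also gives an a priori estimate.

\begin{cor}\label{apriori}
Let the $h_i$ be positive and Lipschitz, and let $\mu_{p,i}=1+\alpha_{p,i}$. Suppose that no $\rho_i$ has the form $2\pi\sum_{p\in\mathcal V}\sigma_{p,i}+4\pi m$ with $\sigma_p\in\Sigma(\mu_p)$ and $m\in\mathbb Z_{\ge0}$. Then the solutions of \eqref{global} with mean zero are uniformly bounded on compact subsets of $M\setminus\mathcal V$.
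\end{cor}

We point out one limitation. The sequences constructed for Theorem \ref{main} satisfy \eqref{H} with some $\theta>0$ depending on the trajectory. If one requires $\theta=1$ with $\alpha$ fixed, or bounds on higher derivatives, then $\Sigma(\mu)$ still contains all local masses, but we do not claim that all its elements occur. Proposition \ref{C1} gives elements that do occur with $\theta=1$ and $\alpha$ fixed.

Several of our tools come from earlier work. The flat connection and the highest weight description of solutions are classical \cite{kostant,lsav}; see \cite{klnw} for singular sources. Monodromy was used to restrict masses and cone angles in \cite{lwyz,lyz,mp}, and the congruence $\gamma\in W\mu+Q$ appears for $A_2$ in \cite{llwyz}. The selection of scales follows the idea of \cite{lwz,lwyz}. The equilibrium equations in Section 4 are Bethe equations, whose exact solutions are tied to the Weyl group \cite{mv,frenkel}. There are two main new steps. Theorem \ref{resolve} resolves an arbitrary blowup limit into corners of types (W) and (L). Lemma \ref{equil} shows that every resonant vector admits \emph{approximate} equilibria, and variable coefficients can absorb the error.

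The paper is organized as follows. Section 2 studies the total mass of limit systems. In Section 3 we select the bubbling scales and obtain a trajectory. Section 4 contains two lemmas, which we use in Section 5 to construct blowup solutions. The proofs are completed in Section 6.

\section{Total mass for limit systems}

We work on the cylinder $X=\mathbb C/2\pi\ii\mathbb Z$, with $\zeta=t+\ii\phi$, $z=e^\zeta$ and $\partial=\partial_\zeta$. For $J\subset\{1,\dots,n\}$ we consider $\fa$-valued solutions of
\begin{equation}\label{cyl}
-\Delta w=\sum_if_ie_i,\qquad f_i=h_ie^{w_i}\ (i\in J),\qquad f_i=0\ (i\notin J).
\end{equation}

\subsection{Two conservation laws}
Let $G$ be the simply connected complex group with Chevalley generators $e_i,E_i,F_i$, where $[E_i,F_j]=\delta_{ij}e_i$, $[v,E_i]=v_iE_i$ and $[v,F_i]=-v_iF_i$ for $v\in\fa$. Let $G_c$ be the compact form defined by $E_i^*=F_i$, with the invariant metric extending that of $\fa$. It is standard that the distance between the conjugacy classes of $e^{2\pi\ii v}$ and $e^{2\pi\ii v'}$ in $G_c$ is $2\pi\dist(v',Wv+Q)$. Put $q_i=\frac12\sqrt{f_i}$ and
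\begin{equation}\label{conn}
A=\Big(-\frac12\partial w+\sum_iq_iF_i\Big)d\zeta+\Big(\frac12\bar\partial w-\sum_iq_iE_i\Big)d\bar\zeta.
\end{equation}
This is a $G_c$-connection. The coefficient of $d\zeta\wedge d\bar\zeta$ in its curvature $F_A=dA+A\wedge A$ is
\begin{equation}\label{curv}
\frac14\Big(\Delta w+\sum_if_ie_i\Big)-\frac12\sum_iq_i\big(\partial\log h_i\,E_i+\bar\partial\log h_i\,F_i\big).
\end{equation}
The conjugacy classes of the holonomies along the two boundary circles of an annulus are at distance at most $\int|F_A|$, as one sees in the radial gauge. The same holds for a disk, with the identity as one of the holonomies.

For $S\subset\{1,\dots,n\}$ let $\pi_S$ be the orthogonal projection onto the span of $\{e_i\}_{i\in S}$. Write $j\sim S$ if $j\notin S$ is adjacent to $S$. Extend $(\cdot,\cdot)$ bilinearly and let $\Theta_S=(\pi_S\partial w,\pi_S\partial w)$. Then $\bar\partial\Theta_S=-\frac12\sum_jf_j(\pi_Se_j,\partial w)$. For $j\in S$ the summand is $d_j(\partial f_j-f_j\partial\log h_j)$. Integration over a domain $D$ gives the Pohozaev inequality
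\begin{equation}\label{P}
\Big|\oint_{\partial D}\Theta_S\,d\zeta\Big|\le C\sum_j\Big(\int_{\partial D}f_j+\int_Df_j|\nabla\log h_j|\Big)+C\sum_{j\sim S}\int_Df_j|\nabla w|.
\end{equation}

\subsection{Profiles}
\begin{lem}\label{puncture}
Suppose that $u=2(\lambda-\one)\log|z|+\sum_{i\in J}V_ie_i+O(1)$ near $z=0$, where $V_i=-\frac1{2\pi}\log|\cdot|*g_i$, and $g_i$ is integrable, compactly supported and comparable to $e^{u_i}$ near $0$. Then for $i\in J$ we have $\lambda_i>0$, $V_i$ is bounded near $0$, and $|z||\nabla V_i|=O(|z|^c)$ for some $c>0$.
\end{lem}
\begin{proof}
By \cite{bm}, $e^{|V_i|}\in L^q_{loc}$ for all finite $q$. H\"older's inequality then gives $\lambda_i\ge0$. If $\lambda_i>0$, it also gives $g_i\in L^q$ near $0$ for some $q>1$, so $V_i$ is bounded.

Suppose $J_0=\{i\in J:\lambda_i=0\}$ is not empty. Inverses of Cartan matrices have nonnegative entries. Hence there are $a_i\ge0$, $i\in J_0$, with sum $1$ and $\sum_ia_ik_{ij}\ge0$ for $j\in J_0$. As each $V_j$ is bounded below, $\sum a_iu_i\ge-2\log|z|-C$. By convexity this contradicts integrability. So $g_i=O(|z|^{2\lambda_i-2})$ with $\lambda_i>0$, which gives the gradient bound.
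\end{proof}

A \emph{profile} is a function $w$ on $X$ such that
\begin{equation}\label{profile}
\partial w=\gamma^--\frac1{4\pi}\int_X\frac{d\nu(\zeta')}{1-e^{\zeta'-\zeta}},\qquad \nu=\sum_{i\in J}e^{w_i}e_i+4\pi\sum_{p\in Z}\beta_p\delta_p.
\end{equation}
Here $\gamma^-\in\fa$, the $e^{w_i}$ with $i\in J$ are integrable, $Z$ is finite, and $\beta_p\ne0$ has nonnegative coefficients $\omega_i(\beta_p)$. Thus $w$ solves \eqref{cyl} off $Z$ with $h_i=1$. Put $\gamma^+=\gamma^--\nu(X)/4\pi$. Lemma \ref{puncture}, applied at $p\in Z$ and at both ends of $X$, gives
\begin{equation}\label{ends}
\begin{gathered}
\gamma_i^->0>\gamma_i^+\quad\text{and}\quad(\beta_p)_i<1\qquad(i\in J),\\
w=2\gamma^\pm t+c^\pm+O(e^{-c|t|})\quad\text{in $C^1$ as }t\to\pm\infty.
\end{gathered}
\end{equation}
It also shows that the holonomy of the flat connection $A$ on a small circle about $p$ tends to $e^{2\pi\ii\beta_p}$ as the circle shrinks. So this holonomy is trivial exactly when $\beta_p\in Q_+$. In that case $(\beta_p)_i\le0$ for $i\in J$, the $f_i$ are bounded near $p$, and
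$$a_p=\lim_{\zeta\to p}\Big(\partial w+\frac{\beta_p}{\zeta-p}\Big)$$
exists. Moreover
\begin{equation}\label{res}
\lim_{r\to0}\oint_{|\zeta-p|=r}\Theta_S\,d\zeta=-4\pi\ii\,(\pi_S\beta_p,a_p).
\end{equation}
We call the profile \emph{balanced} if, for every $p\in Z$, we have $\beta_p\in Q_+$ and $(\beta,a_p)=0$ for each component $\beta$ of $\beta_p$. Let $W_J$ be the group generated by $r_i$, $i\in J$.

\begin{thm}\label{resolve}
For every balanced profile there is $\tau_0\in W_J$ such that, for every $\tau\in W_J$, the vector $\delta=\tau\gamma^--\tau\tau_0\gamma^+$ belongs to $\sum_p\beta_p+Q_+$ and is resonant with $\tau\gamma^-$.
\end{thm}

We need two facts from Lie theory. Let $G_J\subset G$ be the Levi subgroup generated by the torus $\mathsf T=\exp\fa_{\mathbb C}$ and the root groups of $E_i,F_i$, $i\in J$. Let $\mathsf B=\mathsf{TN}$ and $\mathsf B^-=\mathsf{TN}^-$ be its upper and lower Borel subgroups, and let $\mathfrak b,\mathfrak n$ be the Lie algebras of $\mathsf B,\mathsf N$. We write $\dot\tau\in G_J$ for a representative of $\tau\in W_J$. Let $\mathsf v_i$ be a highest weight vector of the fundamental representation of $G$ with highest weight $\omega_i$, of length one for a $G_c$-invariant norm.

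\begin{lem}\label{lie}
(a) Let $\Phi$ be a smooth map into $G_J$ with $\Phi^{-1}\bar\partial\Phi\in\mathfrak n$ and $\Phi^{-1}\partial\Phi\in\frac12\sum_{i\in J}F_i+\mathfrak b$. Then $w^\Phi=-\sum_i\log|\Phi\mathsf v_i|^2e_i$ solves \eqref{cyl} with $h_i=1$.

(b) Let $\mathsf n\in\mathsf N^-$ and $\gamma\in\fa$ satisfy $\Ad(\mathsf n^{-1})\gamma=\gamma-\sum_{i\in J}c_iF_i$, with all $c_i\ne0$. Then for all $\tau\in W_J$ and all $i$, the component of $\mathsf n\mathsf v_i$ of weight $\omega_i\circ\tau$ is nonzero.
\end{lem}
\begin{proof}
(a) The Iwasawa decomposition has the form $\Phi=\Psi e^{-w/2}\mathsf u$, with $\Psi$ unitary, $\mathsf u\in\mathsf N$ and $w=w^\Phi$. Hence
$$\Psi^{-1}\bar\partial\Psi\in\tfrac12\bar\partial w+\mathfrak n,\qquad\Psi^{-1}\partial\Psi\in\tfrac12\sum_{i\in J}e^{w_i/2}F_i+\mathfrak b.$$
Since $\Psi^{-1}d\Psi$ is skew-Hermitian, it equals \eqref{conn}. It is flat, so \eqref{curv} gives the equation.

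(b) Use the Bruhat decomposition $\dot\tau\mathsf n=b^-\dot\tau_1b$, with $b^-\in\mathsf B^-$ and $b\in\mathsf B$. The element $Y=\Ad(b)(\gamma-\sum c_iF_i)$ has a nonzero $F_i$-component for each $i\in J$. On the other hand $\Ad(\dot\tau_1)Y=\Ad(b^-)^{-1}\tau\gamma$ lies in the Lie algebra of $\mathsf B^-$. So $\tau_1$ keeps every simple root positive, and $\tau_1=1$. Therefore $\dot\tau\mathsf n\mathsf v_i$ has a nonzero component along $\mathsf v_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{resolve}]
\emph{Step 1: a frame adapted to both ends.} The holonomy around each point of $Z$ is trivial. So on the cover $\mathbb C$ of $X$, with the preimage of $Z$ removed, there is a map $\Psi$ into $G_J\cap G_c$ such that $\Psi^{-1}d\Psi=A$ and $\Psi(\zeta+2\pi\ii)=\mathsf M\Psi(\zeta)$. By \eqref{ends}, $\Psi(t)$ has limits $\mathsf k_\pm$ as $t\to\pm\infty$ along the real axis, and $\mathsf M=\mathsf k_\pm e^{-2\pi\ii\gamma^\pm}\mathsf k_\pm^{-1}$. We claim that
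\begin{equation}\label{dyson}
\Psi(t)=\mathsf k_\pm e^{-t\gamma^\pm}(\mathsf n_\pm+o(1))e^{t\gamma^\pm}\quad\text{as }t\to\pm\infty,
\end{equation}
where $(\mathsf n_\pm,\gamma^\pm)$ satisfies the hypothesis of Lemma \ref{lie}(b).

Consider $t\to-\infty$, the other end being symmetric. We have
$$\Psi^{-1}\Psi_t=\frac\ii2w_\phi+\sum_{i\in J}q_i(F_i-E_i),\qquad q_i=(c_i+o(1))e^{\gamma_i^-t},\quad c_i>0.$$
Expand $\mathsf k_-^{-1}\Psi$ in iterated integrals from $-\infty$, in a finite-dimensional representation, and conjugate by $e^{t\gamma^-}$. The terms of length greater than a large fixed number contribute $o(1)$ in total. In the remaining terms, a letter $F_i$ contributes a factor $O(1)$, a letter $E_i$ contributes $O(e^{2\gamma_i^-t})$, and $w_\phi$ contributes $O(e^{ct})$. So the limit is the same as for the equation $\Psi_0^{-1}\Psi_0'=\sum c_ie^{\gamma_i^-t}F_i$, $\Psi_0(-\infty)=1$. Its solution has the form $e^{-t\gamma^-}\mathsf n_-e^{t\gamma^-}$. Differentiating gives $\gamma^--\Ad(\mathsf n_-^{-1})\gamma^-=\sum c_iF_i$, and the claim follows.

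The intersection of the Borel subgroups $\mathsf k_\pm\mathsf B\mathsf k_\pm^{-1}$ is connected and solvable, and contains a maximal torus of $G_J$. It also contains the semisimple element $\mathsf M$, which therefore lies in one such torus. So there are $g_0\in G_J$ and $\tau_0\in W_J$ with
$$g_0\mathsf Mg_0^{-1}\in\mathsf T,\qquad g_0\mathsf k_-\in\mathsf B,\qquad g_0\mathsf k_+\in\dot\tau_0\mathsf B.$$
The first of these elements has eigenvalues of modulus one, so it is unitary. For $b\in\mathsf B$, the signs in \eqref{ends} show that $e^{t\gamma^\pm}be^{-t\gamma^\pm}$ tends to an element of $\mathsf T$ as $t\to\pm\infty$. Thus, for some $\mathsf t_\pm\in\mathsf T$,
\begin{equation}\label{frame}
g_0\Psi(t)=\begin{cases}e^{-t\gamma^-}(\mathsf t_-\mathsf n_-+o(1))e^{t\gamma^-},&t\to-\infty,\\ \dot\tau_0e^{-t\gamma^+}(\mathsf t_+\mathsf n_++o(1))e^{t\gamma^+},&t\to+\infty.\end{cases}
\end{equation}

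\emph{Step 2: counting zeros.} Let $\Phi=g_0\Psi e^{-w/2}$. It satisfies the hypothesis of Lemma \ref{lie}(a), so $\xi_i=\Phi\mathsf v_i$ is holomorphic. Since $|\xi_i|^2$ is comparable to $e^{-\omega_i(w)}$, the map $\xi_i$ is entire and vanishes to order exactly $\omega_i(\beta_p)$ at $p$.

Fix $\tau\in W_J$ and let $\varphi_i$ be the coordinate of $\xi_i$ in the one-dimensional weight space $\omega_i\circ\tau$. Under $\zeta\mapsto\zeta+2\pi\ii$ it is multiplied by a constant of modulus one, and it grows at most exponentially in $|t|$. Hence it is a real power of $z$ times a polynomial in $z$. By \eqref{frame} and Lemma \ref{lie}(b), its lowest and highest exponents are $-\omega_i(\tau\gamma^-)$ and $-\omega_i(\tau\tau_0\gamma^+)$. So $\varphi_i$ has exactly $\omega_i(\delta)$ zeros on $X$. This proves $\delta\in\sum\beta_p+Q_+$.

\emph{Step 3: a deformation that preserves balance.} For $s>0$ put $\mathsf a_s=\exp(s\tau^{-1}\one)$ and $w^s=w^{\mathsf a_s\Phi}$. This function is defined on $X\setminus Z$, because $\mathsf a_s$ commutes with $g_0\mathsf Mg_0^{-1}$. It solves \eqref{cyl} with $h_i=1$, and $w^s-w$ is smooth across $Z$. With $\mathsf g=\mathsf a_sg_0$, we have by \eqref{conn}
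$$\omega_i(w^s-w)=-\log|\mathsf g\Psi\mathsf v_i|^2,\qquad\partial|\mathsf g\Psi\mathsf v_i|^2=q_i\langle\mathsf g\Psi F_i\mathsf v_i,\mathsf g\Psi\mathsf v_i\rangle.$$
So $\partial(w^s-w)(p)$ is a combination of those $e_i$ for which $q_i(p)\ne0$, and these satisfy $(\beta_p,e_i)=0$. Such an $e_i$ is orthogonal to each component $\beta$ of $\beta_p$. Indeed, if $i$ is in the support of $\beta_p$, at most one of the numbers $(\beta,e_i)$ can be nonzero. Otherwise they are all nonpositive. Therefore the balance conditions hold for $w^s$ too.

\emph{Step 4: resonance.} Among the weights of the $i$th fundamental representation, $\omega_i\circ\tau$ is the unique one that is largest on $\tau^{-1}\one$. Hence $e^{-2s\omega_i(\one)}|\mathsf a_s\xi_i|^2$ decreases to $|\varphi_i|^2$ as $s\to\infty$. The logarithms of these functions are subharmonic, so $\nabla w^s$ is bounded in $L^1_{loc}(X)$. Away from the zeros of the $\varphi_i$,
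$$w^s+2s\one\to w^\infty:=-\sum_i\log|\varphi_i|^2e_i$$
smoothly, and all the densities $f_i^s$ tend to zero. If $\omega_j(\delta)=0$, then $\varphi_j$ has no zeros. Since $k_{jl}\le0$ for $l\ne j$, in this case $f_j^s\to0$ locally uniformly on all of $X$.

Let $\delta'$ be a component of $\delta$, with support $S$. By Step 2, $\pi_S\beta_p$ is a sum of components of $\beta_p$. Apply \eqref{P} to $w^s$ on $\{|t|<R\}$ minus small disks about $Z$. By \eqref{res} and Step 3, the disks contribute nothing as they shrink. Let $s\to\infty$ and then $R\to\infty$. As $\partial w^\infty$ tends to $\tau\gamma^-$ and $\tau\tau_0\gamma^+$ at the two ends, we obtain $|\pi_S\tau\gamma^-|=|\pi_S\tau\gamma^--\delta'|$. This is the same as $|\tau\gamma^--\delta'|=|\tau\gamma^-|$.
\end{proof}

\section{Bubbling analysis by a selection of scales}

Let $u^k$ satisfy \eqref{local}--\eqref{A}, with local mass $\sigma$. Until Lemma \ref{neck} we allow strengths $\alpha^k\to\alpha$, and write $\mu^k$ accordingly. We pass to subsequences freely. With $x=e^\zeta$, the function $w^k=u^k+2t\one$ solves \eqref{cyl} on $\{t<0\}$ with $J=\{1,\dots,n\}$, and $|\nabla\log h_i^k|\le Ce^{\theta t}$ there. Its average $\bar w^k(t)$ over circles has derivative $2\gamma^k(t)$, where
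$$\gamma^k(t)=\mu^k-\frac1{4\pi}\sum_ie_i\int_{\{t'<t\}}f_i^k.$$
For $t\le-1$, Green's formula and \eqref{A} give
\begin{equation}\label{green}
\partial w^k=\mu^k-\frac1{4\pi}\sum_ie_i\int\frac{f_i^k(\zeta')}{1-e^{\zeta'-\zeta}}+O(e^t),
\end{equation}
and hence
\begin{equation}\label{osc}
|\partial w^k-\gamma^k(t)|\le Ce^t+C\sum_i\int\frac{e^{-|t-t'|}}{\min\{1,|\zeta-\zeta'|\}}f_i^k(\zeta').
\end{equation}
Since $-\Delta w_i^k\le2f_i^k$, the estimate of Brezis--Merle \cite{bm} applies to each component separately. There is $\varepsilon_0>0$ such that, on disks of radius $r\le1$,
\begin{equation}\label{BM}
\int_{D_{2r}}f_i^k\le\varepsilon_0\quad\Longrightarrow\quad\sup_{D_r}f_i^k\le Cr^{-2}\int_{D_{2r}}f_i^k.
\end{equation}
For fixed $k$, the holonomy of $A$ along the circle at $t$ tends to $e^{-2\pi\ii\mu^k}$ as $t\to-\infty$. By \eqref{curv} and the Cauchy--Schwarz inequality, $\int_{\{t'<t\}}|F_A|\le Ce^{\theta t}$. Therefore
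\begin{equation}\label{hol}
\text{the holonomy at $t$ is within $Ce^{\theta t}$ of the conjugacy class of }e^{-2\pi\ii\mu^k}.
\end{equation}

Take any $t^k\to-\infty$. By Jensen's inequality, $\bar w_i^k(t^k)$ is bounded above. We may assume that it converges for $i$ in a set $J$ and tends to $-\infty$ otherwise, and that the measures $\sum_if_i^k(\cdot+t^k)e_i$ converge locally to a measure $\nu$. By \eqref{BM}, $\nu$ has a finite set $Z$ of atoms, and the densities are locally bounded off $Z$. After constants are added to the components $i\notin J$, the translates $w^k(\cdot+t^k)$ converge in $C^1_{loc}(X\setminus Z)$, and their gradients converge in $L^1_{loc}(X)$. By \eqref{green}, the limit $w$ is a profile.

\begin{prop}\label{limit}
This profile is balanced, and $\gamma^\pm\in W\mu+Q$.
\end{prop}
\begin{proof}
The second assertion follows from \eqref{hol} and \eqref{ends}. On a small disk $D_r$ about $p\in Z$ we have $\int_{D_r}|F_A|\to0$ as $k\to\infty$. So the limit holonomy on $\partial D_r$ is trivial, and $\beta_p\in Q_+$.

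Let $\beta$ be a component of $\beta_p$, with support $S$. If $j\sim S$, the $j$th limit measure has no atom at $p$, so $f_j^k$ is uniformly bounded near $p$ by \eqref{BM}. Apply \eqref{P} on $D_r$, let $k\to\infty$, and then let $r\to0$. By \eqref{res} we get $(\beta,a_p)=0$.
\end{proof}

The set $W\mu+Q$ is uniformly discrete. Hence the mass of a limit profile with $\nu\ne0$ has a positive lower bound. We can therefore select a maximal family $t_1^k<\dots<t_m^k$ of sequences tending to $-\infty$, with diverging mutual distances and with nonzero limit measures. By maximality, \eqref{BM} and Proposition \ref{limit}, for every $\eta>0$ there is $R$ such that, for large $k$,
\begin{equation}\label{quiet}
f_i^k\le\eta,\quad\dist(\gamma^k(t),W\mu+Q)\le\eta\qquad\text{if }t\le-R\text{ and }\min_b|t-t_b^k|\ge R.
\end{equation}
By continuity, $\gamma^k$ stays near a single point of $W\mu+Q$ on each of these $m+1$ intervals. Call these points $\gamma^{(0)},\dots,\gamma^{(m)}$. Then
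\begin{equation}\label{chain}
\gamma^{(0)}=\mu,\qquad\gamma^{(m)}=\mu-\frac12\sum_i\sigma_ie_i,
\end{equation}
and the $b$th profile has $\gamma^-=\gamma^{(b-1)}$ and $\gamma^+=\gamma^{(b)}$. We denote its set $J$ by $J_b$, and the element given by Theorem \ref{resolve} by $\tau_b$. That theorem shows that $|\gamma^{(b)}|=|\mu|$ for all $b$.

\begin{lem}\label{neck}
If $\alpha^k=\alpha$, then for $1\le b<m$,
$$\bar w^k(t^k_{b+1})-\bar w^k(t_b^k)=2(t_{b+1}^k-t_b^k)\gamma^{(b)}+O(1).$$
\end{lem}
\begin{proof}
Write $\gamma=\gamma^{(b)}$ and $I_0=\{i:\gamma_i=0\}$. Take $\eta$ small in \eqref{quiet}, and work on $[t_-,t_+]=[t_b^k+R+2,\,t_{b+1}^k-R-2]$. Put $\kappa(t)=e^{-c(t-t_-)}+e^{-c(t_+-t)}$ with $c>0$ small. The constants below do not depend on $\eta$ or $R$.

By \eqref{osc}, $\nabla w^k$ is bounded, so $f_i^k$ is comparable to $e^{\bar w_i^k}$. For $i\notin I_0$ the slope of $\bar w_i^k$ has a fixed sign and is bounded away from zero. This gives $q_i\le C\kappa$. For the other indices define
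$$\Lambda(t)=\gamma-\gamma^k(t)+\frac12\sum_{i\in I_0}e^{\bar w_i^k(t)/2}(E_i+F_i),\qquad|\Lambda|\le C\sqrt\eta.$$
For $i\in I_0$ the slope of $\bar w^k_i$ has modulus at most $\frac12$. So \eqref{osc} yields $|\partial w^k-\gamma^k|\le C(\kappa+|\Lambda|^2)$. Since $h_i^k=1+O(\kappa)$, it follows that
$$A(\partial_\phi)=-\ii(\gamma-\Lambda)+O(\kappa+|\Lambda|^2).$$
The Hermitian element $\Lambda$ commutes with $\gamma$. Hence $\gamma-\Lambda$ is $G_c$-conjugate to $\gamma+\lambda$, where $\lambda\in\fa$ and $|\lambda|=|\Lambda|$. As $\gamma\in W\mu+Q$ and $\lambda$ is small, \eqref{hol} gives
$$|\Lambda|=\dist(\gamma+\lambda,W\mu+Q)\le C(\kappa+|\Lambda|^2).$$
For small $\eta$ we conclude that $|\gamma^k-\gamma|\le|\Lambda|\le C\kappa$. Now integrate.
\end{proof}

\begin{prop}\label{necessary}
If $\alpha^k=\alpha$, then $\sigma\in\Sigma(\mu)$.
\end{prop}
\begin{proof}
We may assume $m\ge1$. The points $y^{(b)}=\frac12\bar w^k(t_b^k)$ and the lengths $l_b=t_{b+1}^k-t_b^k$ satisfy the homogeneous linear system
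$$y^{(b+1)}-y^{(b)}=l_b\gamma^{(b)},\qquad y_i^{(b)}=0\quad(i\in J_b)$$
up to bounded errors. So they are at bounded distance from an exact solution. Since $l_b\to\infty$, and $y_i^{(b)}\to-\infty$ for $i\notin J_b$, there is an exact solution with $l_b>0$ and with $y_i^{(b)}<0$ for $i\notin J_b$.

Join these points by segments. Add an incoming ray of velocity $\mu$ and a short outgoing segment of velocity $\gamma^{(m)}$. By \eqref{ends}, this polygon lies in $\mathcal C$ except at its vertices. Now unfold it, by applying $\tau_1\cdots\tau_b$ to the edge that leaves $y^{(b)}$. The result is continuous, because $\tau_b$ fixes $y^{(b)}$. Translate it by a small generic vector, so that its vertices avoid the reflecting hyperplanes of $W$ and its edges avoid their pairwise intersections. Finally fold it back by the map $\fa\to\fa/W=\overline{\mathcal C}$.

Each crossing of a hyperplane becomes a corner of type (W). The stabilizer of $y^{(b)}$ is $W_{J_b}$, so at the $b$th vertex the velocity changes from $\tau\gamma^{(b-1)}$ to $\tau\tau_b\gamma^{(b)}$ for some $\tau\in W_{J_b}$. By Theorem \ref{resolve}, this is either no change or a corner of type (L). The initial and final velocities are still those in \eqref{chain}.
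\end{proof}

\section{Two lemmas}

Let $\beta=\sum_{a=1}^Ne_{i(a)}\in Q_+$ be resonant with $\gamma$. For distinct $z_1,\dots,z_N\in\mathbb C^*$ define
\begin{equation}\label{force}
P_a(\mathbf z)=(e_{i(a)},\gamma)-d_{i(a)}-\sum_{b\ne a}(e_{i(a)},e_{i(b)})\frac{z_a}{z_a-z_b}.
\end{equation}
This is the force on a bubble of the component $i(a)$ placed at $z_a$.

\begin{lem}\label{equil}
(a) There are $c,C>0$ such that for each large $s$ there is $\mathbf z$ with
$$s^{-1}\le|z_a|\le s,\qquad|z_a/z_b-1|\ge s^{-1}\ (a\ne b),\qquad|P(\mathbf z)|\le Cs^{-c}.$$

(b) Suppose that the only nonzero $\beta'\in Q_+\cap(\beta-Q_+)$ which have connected support and are resonant with $\gamma$ are the components of $\beta$. Then $P(\mathbf z)\to0$ along a sequence with $C^{-1}\le|z_a|\le1$.
\end{lem}
\begin{proof}
Join $a$ and $b$ by an edge if $(e_{i(a)},e_{i(b)})\ne0$. The components of this graph correspond to those of $\beta$. They do not interact in \eqref{force}, and each can be rotated and dilated separately without changing $P$.

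We first show that $\inf|P|=0$. For this we may assume that the graph is connected. We have
\begin{equation}\label{sum}
\sum_aP_a=(\beta,\gamma)-\tfrac12|\beta|^2=0.
\end{equation}
In the variables $\log z_a$, the Jacobian matrix of $P$ is the Laplacian of the graph with edge weights $(e_{i(a)},e_{i(b)})z_az_b(z_a-z_b)^{-2}$. By the matrix-tree theorem, a principal minor of order $N-1$ is the sum, over all spanning trees, of the products of these weights. Take $z_a=e^{sx_a}$, where the $x_a$ are real and distinct, with distinct mutual distances. Then there is a unique spanning tree of least total length, and its term dominates as $s\to\infty$. So the rational map $P$ has rank $N-1$ somewhere. Its image is therefore dense in the hyperplane \eqref{sum}, and $\inf|P|=0$.

The minimum of $|P|$ under the first two constraints in (a) is a semialgebraic function of $s$. It tends to zero, so it is $O(s^{-c})$ for some $c>0$. This proves (a).

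For (b), take a sequence with $P\to0$, normalized so that $\max|z_a|=1$ on each component of the graph. Suppose that along a subsequence all $z_a$ converge and some tend to $0$. Let $\mathcal A$ be a connected component of the set of these indices, and let $\beta'=\sum_{a\in\mathcal A}e_{i(a)}$. Then $\sum_{a\in\mathcal A}P_a\to(\beta',\gamma)-\frac12|\beta'|^2$. So $\beta'$ is resonant with $\gamma$. It is not a component of $\beta$, which is a contradiction.
\end{proof}

The second lemma turns a sum of bubbles into an exact solution, by changing the coefficients only on the cores of the bubbles. On $\{t\le0\}$ let
$$w^0=\ell(t)+\sum_aU_ae_{i(a)},$$
where $\ell$ is affine, the finitely many functions $U_a$ are smooth, and $w^0-2\mu t$ is bounded. Let $0\le\eta_a\le1$ be smooth functions, whose supports are disjoint when their indices $i(a)$ agree. Suppose that $-\Delta U_a>0$ on the \emph{core} $\operatorname{supp}\eta_a$, and define there
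$$G_a=w^0_{i(a)}-\log(-\Delta U_a).$$
With $\eta^i=\sum_{i(a)=i}\eta_a$ and $\|F\|_*=\sup(1+|t|)^3|F|$, put
$$\mathcal E=\sum_i\|(1-\eta^i)e^{w_i^0}\|_*+\sum_a\|(1-\eta_a)\Delta U_a\|_*.$$

\begin{lem}\label{glue}
There is $C$, depending only on $\mathbf K$, such that if $\mathcal E\le1/C$, there is a smooth $v$ with $v|_{t=0}=0$ and $\|v\|_{C^1}+\|\Delta v\|_*\le C\mathcal E$ for which $w=w^0+v$ solves $-\Delta w=\sum_ih_ie^{w_i}e_i$, where
\begin{equation}\label{h}
h_i=1+\sum_{i(a)=i}\eta_a(e^{-G_a-v_i}-1).
\end{equation}
\end{lem}
\begin{proof}
Since $e^{w_i-G_a-v_i}=-\Delta U_a$ for $i=i(a)$, the system is equivalent to
\begin{equation}\label{v}
-\Delta\omega_i(v)=(1-\eta^i)e^{w_i^0+v_i}+\sum_{i(a)=i}(1-\eta_a)\Delta U_a.
\end{equation}
The bounded solution of $-\Delta v=F$ on the half cylinder, with $v|_{t=0}=0$, satisfies $\|v\|_{C^1}\le C\|F\|_*$. So the contraction mapping principle solves \eqref{v} in the unit ball of $C^0$.
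\end{proof}

\section{Blowup solutions with prescribed local mass}

We use two kinds of bubbles. A \emph{ring bubble} with exponent $g_a>0$ is
$$U_a=-\log(1+e^{2g_a(t-t_a)}),\qquad-\Delta U_a=4g_a^2e^{2g_a(t-t_a)+2U_a}.$$
A \emph{point bubble} at $z_a=e^{\zeta_a}$, for which we set $t_a=\log|z_a|$ and $g_a=1$, is
$$U_a=-\log(|1-z/z_a|^2+\epsilon_a^2),\qquad-\Delta U_a=4\epsilon_a^2e^{2(t-t_a)+2U_a}.$$
In both cases $-\Delta U_a$ has integral $4\pi g_a$ over $X$. As $k_{ii}=2$, the function $U_a$ cancels in $G_a$. For a point bubble we always determine $\epsilon_a$ by the equation $G_a(\zeta_a)=0$, evaluated with the other $\epsilon_b$ set to zero. For its cutoff we take $\eta_a=1$ on $D_{\varrho/2}(\zeta_a)$, with support in $D_\varrho(\zeta_a)$ and $|\nabla\eta_a|\le C/\varrho$.

\begin{prop}\label{sufficient}
Every $\sigma\in\Sigma(\mu)$ is the local mass of a sequence satisfying \eqref{local}--\eqref{A}, with each $h_i^k$ smooth.
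\end{prop}
\begin{proof}
Let $y$ be a trajectory for $\sigma$, with corners at $s_1<\dots<s_m<0$ and $y(s)=y_*+\mu s$ for $s\le s_1$. Fix $\kappa>0$ smaller than a third of all the gaps between $s_1,\dots,s_m,0$. We choose $\varepsilon>0$ small and then let $L\to\infty$. The constants $c,C$, and those in $O(\cdot)$, do not depend on $\varepsilon$ or $L$.

Take $\ell(t)=2(Ly_*+\mu t)$, and let
$$\hat w(t)=\ell(t)-2\sum_ag_a(t-t_a)_+e_{i(a)}$$
be the piecewise linear model of $w^0$. We choose the bubbles corner by corner. Let $\gamma$ be the incoming velocity at $s_b$.

At a corner (W) on the $i$th wall we have $\gamma_i>0$. We place a ring bubble with $i(a)=i$ and $g_a=\gamma_i$, at the time $t_a$ near $Ls_b$ at which $\hat w_i(t_a)=\log(4g_a^2)$. Its cutoff equals $1$ for $|t-t_a|\le\kappa L/2$, vanishes for $|t-t_a|\ge\kappa L$, and has bounded gradient.

At a corner (L) we take the configuration of Lemma \ref{equil}(a) with $s=e^{\varepsilon L}$, dilate it by $e^{Ls_b}$, and place point bubbles there, with $\varrho=e^{-3\varepsilon L}$.

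The walls are met transversally. By induction on $b$ we therefore have $t_a=Ls_b+O(\varepsilon L)$, and
\begin{equation}\label{model}
\hat w(t)=2Ly(t/L)+O(\varepsilon L)\quad\text{uniformly for }t\le0.
\end{equation}
For a point bubble, $\log\epsilon_a^2=2Ly_{i(a)}(s_b)+O(\varepsilon L)\le-cL$, since $y(s_b)\in\mathcal C$.

We now estimate $\mathcal E$. Every bubble satisfies $U_a\ge-2g_a(t-t_a)_+-C$. Where $\eta_a\ne1$, it also satisfies $U_a\le-2g_a(t-t_a)_++C\varepsilon L$. Since $k_{ij}\le0$ for $i\ne j$, we get $w_i^0\le\hat w_i+C\varepsilon L$ where $\eta^i\neq1$. On this set $t/L$ stays away from the corners on the $i$th wall, so \eqref{model} gives $w_i^0\le-c(L+|t|)$. Together with the formulas for $\Delta U_a$, this yields $\mathcal E\le e^{-cL}$. Hence Lemma \ref{glue} applies.

On the core of a ring bubble, each other $U_b$ differs from $-2g_b(t-t_b)_+$ by $O(e^{-cL})$ in $C^1$. By the choice of $g_a$ and $t_a$, we have $G_a=O(e^{-cL})$ in $C^1$ there. For a point bubble, direct differentiation gives
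\begin{equation}\label{Ga}
G_a(\zeta_a)=O(e^{-cL}),\qquad d_{i(a)}\partial G_a(\zeta_a)=P_a+O(e^{-cL}),
\end{equation}
and $|\nabla^2G_a|\le Ce^{2\varepsilon L}$ on its core. Hence $|\nabla G_a|+|G_a|/\varrho\le Ce^{-c\varepsilon L}$ on the core.

By \eqref{h}, $|\nabla\log h_i|\le Ce^{-c\varepsilon L}$ on the cylinder. Also $h_i=1$ for $t\le-CL$. So $|\nabla\log h_i|\le Ce^{\theta t}$ for a fixed small $\theta>0$, which is \eqref{H}. The function $u=w-2t\one$ solves \eqref{local}. It tends to $-\infty$ uniformly on compact subsets of $\overline B_1\setminus\{0\}$, and its oscillation on $\partial B_1$ tends to zero. The mass of its $i$th component in any fixed $B_r$ tends to $4\pi\sum_{i(a)=i}g_a$. Since the final velocity of $y$ is $\mu-\sum_ag_ae_{i(a)}$, the local mass is $\sigma$.
\end{proof}

For a single corner of type (L) at the end of a trajectory we can often do better. We regard roots as linear forms on $\fa$, the simple roots being $v\mapsto v_i$.

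\begin{prop}\label{C1}
Let $\gamma\in W\mu$, and suppose that no positive root takes a negative integer value on $\gamma$. Let $\beta\neq0$ be resonant with $\gamma$ and satisfy the hypothesis of Lemma \ref{equil}(b). Then there is a sequence satisfying \eqref{local}--\eqref{A}, with $h_i^k\to1$ in $C^1(\overline B_1)$, which violates \eqref{harnack} and has $\mu-\frac12\sum\sigma_ie_i=\gamma-\beta$.
\end{prop}
\begin{proof}
Fix $k$. By Lemma \ref{equil}(b) and the dilation invariance of $P$, there is a configuration with $|z_a|\le1/k$ and $|P_a|\le|z_a|/k$. We keep it fixed and let $L\to\infty$.

We first build an exact solution in $D=\{|z|<\min|z_a|\}$. Put
$$\psi=-L\one+\gamma\zeta-\sum_a\log(1-z/z_a)e_{i(a)}.$$
With $J=\{1,\dots,n\}$, we solve $\Phi_0^{-1}\partial\Phi_0=\frac12\sum_ie^{\psi_i}F_i$ in the form $\Phi_0=e^{-\zeta\gamma}\mathsf n(z)e^{\zeta\gamma}$, where $\mathsf n:D\to\mathsf N^-$ is holomorphic. We proceed by induction on the height of a positive root $\mathsf r$. The coordinate of $\log\mathsf n$ belonging to $-\mathsf r$ is found by inverting $z\partial_z+\mathsf r(\gamma)$ on a known holomorphic function. This is possible because $\mathsf r(\gamma)\notin\mathbb Z_{\le0}$. It also shows that $\mathsf n\to1$ locally uniformly as $L\to\infty$.

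Let $V_i=-\log|\Phi_0\mathsf v_i|^2$ and $V=\sum V_ie_i$. These functions are single-valued, and they tend to $0$ smoothly on compact subsets of $D\setminus\{0\}$. Lemma \ref{lie}(a), applied to $\Phi_0e^{-\psi}$, gives
$$-\Delta V_i=\exp\Big(2\operatorname{Re}\psi_i+\sum_jk_{ij}V_j\Big).$$
Lemma \ref{lie}(b) applies to $\mathsf n(0)$. The largest value on $\gamma$ of a weight of the $i$th fundamental representation is $\omega_i(\mu)$, and it is taken by a weight $\omega_i\circ\tau$. Hence $V=2(\mu-\gamma)t+O(1)$ as $t\to-\infty$.

Let $t_*=\min_at_a$, and let $\chi(t)$ be a cutoff equal to $1$ for $t\le t_*-2$ and to $0$ for $t\ge t_*-1$. With point bubbles $U_a$ at the $z_a$, put
$$w^0=-2L\one+2\gamma t+\sum_aU_ae_{i(a)}+\chi V.$$
In Lemma \ref{glue} we treat each $\chi V_i$ as one more bubble, with a cutoff equal to $1$ for $t\le t_*-4$ and to $0$ for $t\ge t_*-3$. We have $\epsilon_a=O(e^{-L})$, and $\mathcal E\to0$ for each fixed small $\varrho$.

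Near $x=0$ the right side of \eqref{v} consists only of the terms $\Delta U_a$. So $v\to0$ in $C^1$ with respect to $x$ as well. The functions $G$ of the bubbles $\chi V_i$ are combinations of $\log(1+\epsilon_a^2|1-z/z_a|^{-2})$, and tend to zero in the same sense. On the core of a point bubble, $G_a$ converges smoothly to a function that vanishes at $\zeta_a$, with $\partial$-derivative $P_a/d_{i(a)}$ there. Choosing $\varrho$ small and then $L$ large, we obtain $\|h_i-1\|_{C^1(\overline B_1)}\le C/k$, with $C$ independent of $k$. Adding small constants to $u=w-2t\one$ makes $h_i(0)=1$.

For $L=L(k)$ large enough, \eqref{A} holds, and the mass vector in any fixed $B_r$ tends to $4\pi(\mu-\gamma+\beta)$. Finally $w_{i(a)}(\zeta_a)=\log(4/\epsilon_a^2)+o(1)\to\infty$, so \eqref{harnack} fails.
\end{proof}

\section{Proof of Theorem \ref{main}, Theorem \ref{integer}, Theorem \ref{simple} and the corollaries}

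Theorem \ref{main} is the combination of Propositions \ref{necessary} and \ref{sufficient}.

\begin{proof}[Proof of Theorem \ref{integer}]
Condition (2) says that $\beta=\frac12\sum\sigma_ie_i$ lies in $Q_+$ and is resonant with $\mu$. It implies (1), by a trajectory with at most one corner.

Suppose (1) or (3) holds, so that Section 3 applies. Since $W\mu\subset\mu+Q$, \eqref{chain} gives $\beta\in Q_+$. Let $S$ be a component of its support. For each profile, both $J_b$ and the support of $\gamma^{(b-1)}-\tau_b\gamma^{(b)}$ lie in the support of $\beta$. By Theorem \ref{resolve},
$$|\pi_S\gamma^{(b-1)}|=|\pi_S\tau_b\gamma^{(b)}|=|\pi_S\gamma^{(b)}|.$$
So $|\pi_S(\mu-\beta)|=|\pi_S\mu|$, which is \eqref{PI}.

Finally, assume (2) with $\beta\ne0$. Distinct nonzero vectors $\beta'$ define distinct hyperplanes $\{\gamma:|\gamma-\beta'|=|\gamma|\}$, and different components of $\beta$ involve orthogonal subspaces. So we can choose $\mu^k\to\mu$ such that $\beta$ is resonant with $\mu^k$ and satisfies the hypothesis of Lemma \ref{equil}(b). Apply Proposition \ref{C1} with $\mu^k$ in place of both $\mu$ and $\gamma$. In the resulting sequences the boundary oscillation tends to $0$, the solutions tend to $-\infty$ off the origin, and the total mass tends to $2\pi\sigma$. A diagonal sequence gives (3).
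\end{proof}

We will use the following remark twice. If $\sigma\in\Sigma(\mu)\setminus\{0\}$, $\beta=\frac12\sum\sigma_ie_i$ and $\gamma=\mu-\beta$, then $|\gamma|=|\mu|$ gives $(\gamma,\beta)=-\frac12|\beta|^2$. Hence
\begin{equation}\label{neg}
\gamma_j<0\quad\text{for some }j.
\end{equation}

\begin{proof}[Proof of Corollary \ref{two}]
In rank two every support is connected. So the two kinds of steps are exactly the changes of velocity in (W), with $\gamma_i>0$, and in (L). We must show that every sequence of steps is realized by a trajectory. A step (L) can be made at any point of $\mathcal C$. A first step (W) is realized by choosing the initial ray. Before any later step (W) on the $i$th wall we have $\gamma_i>0$, and the other component of $\gamma$ is negative by \eqref{neg}. So the trajectory, when continued, meets that wall and no other.
\end{proof}

\begin{proof}[Proof of Theorem \ref{simple}]
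We always have $\Gamma(\mu)\subset\Sigma(\mu)$. Indeed, a ray of velocity $\mu$ that ends at a generic point of $\tau^{-1}\mathcal C$ folds to a trajectory with final velocity $\tau\mu$.

Assume \eqref{nonres}. Then no nonzero vector of $Q_+$ is resonant with an element of $W\mu$. So corners (L) cannot occur, and $\Sigma(\mu)=\Gamma(\mu)$. For a sequence of solutions, Theorem \ref{resolve} and induction on $b$ show that $\gamma^{(b)}\in W\mu$, and that $\delta=0$ for every profile. Since $\delta\in\sum\beta_p+Q_+$, no profile has an atom. Hence $w_i^k$ is bounded above where $|t-t_b^k|\le R$. It is bounded above elsewhere by \eqref{quiet} and \eqref{A}. This is \eqref{harnack}.

Now let $|\mu-\beta_0|=|\mu|$ with $\beta_0\in Q\setminus\{0\}$. Choose $\tau\in W$ with $(\tau\beta_0)_i\ge0$ for all $i$. As $\mathbf K^{-1}$ has positive entries, $\tau\beta_0$ lies in $Q_+$ and has full support. It is resonant with $\tau\mu$. Among all $\tau$ for which $\gamma=\tau\mu$ admits a nonzero resonant vector with connected support, take one of least length. For this $\gamma$ take such a vector $\beta$ with $\sum\omega_i(\beta)$ least. Then $\beta$ satisfies the hypothesis of Lemma \ref{equil}(b).

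Let $\tau=r_{i_l}\cdots r_{i_1}$ be a reduced word. The negative values of the positive roots on $\gamma$ are the numbers $-g_j$, where $g_j=(r_{i_{j-1}}\cdots r_{i_1}\mu)_{i_j}>0$. If some $g_j$ were an integer, $g_je_{i_j}$ would be resonant with $r_{i_{j-1}}\cdots r_{i_1}\mu$, contrary to the choice of $\tau$. So Proposition \ref{C1} applies and gives the required sequence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{apriori}]
Normalize a sequence of solutions by $\int_Mh_ie^{u_i^k}=\rho_i$. By \cite{bm} and Green's formula, along a subsequence the mass concentrates at finitely many points at most. Near each point of $M$, in isothermal coordinates and after adding fixed smooth functions, \eqref{local}--\eqref{A} hold. If all local masses vanish, the densities are bounded in $L^q(M)$ for some $q>1$, and the estimate follows.

Otherwise choose a point with nonzero local mass and an index $j$ as in \eqref{neg}. By Lemma \ref{puncture}, the limit of $h_je^{u_j^k}$ has no absolutely continuous part. (For concentration of one component, see also \cite{batt}.) So $\rho_j$ is $2\pi$ times the sum of the $j$th local masses. By Theorem \ref{main} the local mass at $p\in\mathcal V$ lies in $\Sigma(\mu_p)$. By Theorem \ref{integer} the local masses at other points have even integer entries. This contradicts the hypothesis.
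\end{proof}

\begin{thebibliography}{99}
\bibitem{bt} D. Bartolucci, G. Tarantello, Liouville type equations with singular data and their applications to periodic multivortices for the electroweak theory. \emph{Comm. Math. Phys.} 229 (2002), 3--47.
\bibitem{batt} L. Battaglia, G. Mancini, A note on compactness properties of the singular Toda system. \emph{Rend. Lincei Mat. Appl.} 26 (2015), 299--307.
\bibitem{bm} H. Brezis, F. Merle, Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions. \emph{Comm. Partial Differential Equations} 16 (1991), 1223--1253.
\bibitem{frenkel} E. Frenkel, Opers on the projective line, flag manifolds and Bethe Ansatz. \emph{Mosc. Math. J.} 4 (2004), 655--705.
\bibitem{jlw} J. Jost, C. S. Lin, G. Wang, Analytic aspects of the Toda system II: bubbling behavior and existence of solutions. \emph{Comm. Pure Appl. Math.} 59 (2006), 526--558.
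\bibitem{klnw} D. Karmakar, C. S. Lin, Z. Nie, J. Wei, Total masses of solutions to general Toda systems with singular sources. arXiv:1605.07759.
\bibitem{kostant} B. Kostant, The solution to a generalized Toda lattice and representation theory. \emph{Adv. Math.} 34 (1979), 195--338.
\bibitem{kl} T. J. Kuo, C. S. Lin, Estimates of the mean field equations with integer singular sources: non-simple blowup. \emph{J. Differential Geom.} 103 (2016), 377--424.
\bibitem{llwyz} Y. Lee, H. Li, J. Wei, W. Yang, L. Zhang, Degree counting for singular $SU(3)$ Toda systems. arXiv:2611.40595.
\bibitem{lsav} A. N. Leznov, M. V. Saveliev, \emph{Group-Theoretical Methods for Integration of Nonlinear Dynamical Systems}. Birkh\"auser, 1992.
\bibitem{li} Y. Y. Li, Harnack type inequality: the method of moving planes. \emph{Comm. Math. Phys.} 200 (1999), 421--444.
\bibitem{ls} Y. Y. Li, I. Shafrir, Blow-up analysis for solutions of $-\Delta u=Ve^u$ in dimension two. \emph{Indiana Univ. Math. J.} 43 (1994), 1255--1270.
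\bibitem{lwyz} C. S. Lin, J. Wei, W. Yang, L. Zhang, On rank two Toda system with arbitrary singularities: local mass and new estimates. arXiv:1609.02772; \emph{Anal. PDE} 11 (2018), 873--898.
\bibitem{lwz} C. S. Lin, J. Wei, L. Zhang, Classification of blowup limits for $SU(3)$ singular Toda systems. \emph{Anal. PDE} 8 (2015), 807--837.
\bibitem{lyz} C. S. Lin, W. Yang, X. Zhong, A priori estimates of Toda systems, I: the Lie algebras of $A_n$, $B_n$, $C_n$ and $G_2$. \emph{J. Differential Geom.} 114 (2020), 337--391.
\bibitem{mp} G. Mondello, D. Panov, Spherical metrics with conical singularities on a 2-sphere: angle constraints. \emph{Int. Math. Res. Not.} (2016), 4937--4995.
\bibitem{mv} E. Mukhin, A. Varchenko, Critical points of master functions and flag varieties. \emph{Commun. Contemp. Math.} 6 (2004), 111--163.
\bibitem{nie1} Z. Nie, Blowup masses of Toda systems corresponding to the Weyl groups. arXiv:2503.12360.
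\bibitem{nie2} Z. Nie, Analysis of blowup masses in constant-coefficient Toda systems: W-invariants and Weyl orbits. arXiv:2610.38905.
\end{thebibliography}
\end{document}
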